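\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\cC{\mathcal C}
\newcommand\cS{\mathcal S}
\newcommand\OO{\mathcal O}
\newcommand\RR{\mathrm R}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\disc{disc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{Cubic Scrolls and Retract Rationality of Cubic Fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A rational cubic fourfold has an associated K3 surface. We show that this fails for retract rationality, on a dense subset of a Noether--Lefschetz divisor.

Precisely, suppose that a smooth cubic fourfold $X$ contains a cubic scroll, and that some Hodge class has odd intersection with the primitive part of the scroll. We prove that the identity of $X$ extends to a rational map from $\P^5$ to $X$. This yields infinitely many 18-dimensional families of cubic fourfolds whose very general member is retract rational but not rational.
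\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\P^5$ be a smooth complex cubic fourfold with hyperplane class $h$. How far $X$ is from being rational is expected to depend on the lattice $H^{2,2}(X,\Z)$. Two quite different arithmetic conditions on this lattice are known to matter.

\subsection*{Associated K3 surfaces}
Hassett's divisor $\cC_d$ consists of the cubics for which $h^2$ lies in a primitive rank-2 sublattice of $H^{2,2}(X,\Z)$ of discriminant $d$ \cite{Ha00}. The number $d$ is always even. One says that $X$ has an \emph{associated K3 surface} if it lies in some $\cC_d$ with
\begin{equation}\label{adm}\tag{$**$}
d=2n\text{ or }6n,\quad\text{where every prime factor of $n$ is $1$ mod $3$.}
\end{equation}
Addington and Thomas \cite{AT} proved that this is generically equivalent to Kuznetsov's condition that the K3 category of $X$ be the derived category of a K3 surface. The equivalence was extended to all cubics in \cite{BLMNPS}.

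Both conditions were proposed as criteria for rationality. The cubics in $\cC_{14}$, $\cC_{26}$, $\cC_{38}$ and $\cC_{42}$ are rational \cite{RS19,RS23}, as are those on countably many divisors in $\cC_8$ and $\cC_{18}$ \cite{Ha99,AHTV}. The very general cubic is irrational \cite{KKPY}, and Gu\'er\'e \cite{Gu} has shown that a rational cubic must have an associated K3 surface. According to \cite{OAI}, the converse fails for large $d$.

\subsection*{Zero-cycles}
Voisin \cite{Vo17} proved that a cubic in $\cC_d$ has universally trivial $CH_0$ whenever $4\nmid d$. Unlike \eqref{adm}, this condition does not involve the odd primes.

\subsection*{Retract rationality}
A variety is \emph{retract rational} \cite{Sa} if the identity of some dense open subset factors through an open subset of projective space. There are implications
\begin{multline*}
\text{rational}\Longrightarrow\text{stably rational}\Longrightarrow\text{retract rational}\\
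\Longrightarrow CH_0\text{ universally trivial}.
\end{multline*}
The first property requires a K3 surface and the last does not. It is natural to ask where along the chain the K3 surface stops being needed.

\subsection{Our results}
Hassett \cite{Ha99} showed that a cubic containing a plane $P$ is rational if some Hodge class has odd intersection with $h^2-P$. His proof uses a fibration in quadric surfaces. Our main result is an analogue for cubic scrolls.

\begin{thm}\label{MAIN}
Let $X$ be a smooth cubic fourfold containing a smooth cubic scroll $\Sigma$. Suppose that $T\cdot(h^2-\Sigma)$ is odd for some $T\in H^{2,2}(X,\Z)$. Then there is a rational map $\P^5\dashrightarrow X$ which is defined at the generic point of $X$ and restricts to the identity on $X$. In particular $X$ is retract rational.
\end{thm}

No bound on $T$ is required. The general member of $\cC_{12}$ contains a smooth cubic scroll, and we deduce the following.

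\begin{thm}\label{DENSE}
There are infinitely many divisors in $\cC_{12}$ whose very general member is retract rational and has no associated K3 surface. These members are not rational, and they are dense in $\cC_{12}$ for the Euclidean topology.
\end{thm}

The irrationality assertion uses Gu\'er\'e's theorem. Nothing else in the paper depends on it.

These results fall short of the central open problem. We do not decide whether the cubics of Theorem \ref{DENSE} are stably rational, and we prove nothing about the stable rationality of the very general cubic fourfold.

\subsection{Strategy}
We work with Manin's R-equivalence \cite{Ma} over the function field $L=\C(X)$. In Section \ref{Req} we use chords to reduce Theorem \ref{MAIN} to showing that the generic point $\eta\in X(L)$ is R-equivalent to a constant point $o$.

The scroll $\Sigma$ is a hyperplane section of a 6-dimensional affine space of cubic threefold scrolls. Each of these meets $X$ in $\Sigma$ and a residual conic bundle $S$. The class $T$ gives the generic $S$ a zero-cycle of odd degree. In Section \ref{conic} we show that such a cycle makes $\Sym^3S$ stably birational to $\Sym^2S$. This is a birational form of the degree reduction of Colliot-Th\'el\`ene and Coray \cite{CTC}, in the spirit of Koll\'ar's work on symmetric powers \cite{Ko}.

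In Section \ref{scroll} we use this twice. First, three general points of $X$ lie on exactly one surface $S$, and we deduce that adding $o$ to a pair of points is injective on R-equivalence classes. Second, the generic $S$ contains a subscheme of length 3. When the threefold scroll becomes the cone over $\Sigma$ with vertex $\eta$, this subscheme becomes equivalent to $\eta+2o$. It moves over a rational base, so $\eta+2o$ is equivalent to $3o$. Cancelling $o$ twice completes the proof.

Section \ref{lattice} contains the lattice theory for Theorem \ref{DENSE}.

\subsection*{Notation}
All fields have characteristic zero, and varieties are quasi-projective and geometrically integral. We write $f$ for the equation of $X$ and $X^{[n]}$ for its Hilbert scheme of $n$ points, which is smooth for $n\le3$. If the line through $a,b\in X$ does not lie in $X$, its third point of intersection with $X$ is $a\circ b$. For fixed $a$, the map $b\mapsto a\circ b$ is a birational involution.

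\section{R-equivalence on a cubic}\label{Req}

In this section $X$ is any smooth cubic fourfold.

\subsection{Generalities}
Let $Y$ be a projective variety over a field $F$. R-equivalence on $Y(F)$ is generated by the relations $\gamma(0)\sim\gamma(\infty)$ for $F$-morphisms $\gamma\colon\P^1\to Y$. The set $Y(F)/R$ is a birational invariant of smooth projective varieties \cite[Prop.~10]{CTS}.

Let $g\colon Y\dashrightarrow Y'$ be a rational map of smooth projective varieties. We can resolve it by a modification of $Y$ which is an isomorphism over the domain of $g$. This gives a map $g_*\colon Y(F)/R\to Y'(F)/R$ with the following properties; see also \cite{KS}.
\begin{enumerate}
\item[(R1)] $g_*[y]=[g(y)]$ if $g$ is defined at $y$, and $(g'g)_*=g'_*g_*$ if $g'g$ is defined.
\item[(R2)] If $g$ is dominant with rational generic fibre then $g_*$ is bijective.
\item[(R3)] Let $y(s)\in Y(F[\![s]\!])$ have generic point in the domain of $g$, and let $y'\in Y'(F)$ be the limit of $g(y(s))$ at $s=0$. Then $g_*[y(0)]=[y']$.
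\end{enumerate}
For (R3), lift the arc to the resolution.

For a complex variety $Y$ we set $\RR(Y)=\overline Y(L)/R$, where $\overline Y$ is a smooth projective compactification of the smooth locus of $Y$. If $\overline Y$ is rationally connected, all its $\C$-points have the same class, which we call \emph{constant}.

\subsection{From R-equivalence to a retraction}

\begin{prop}\label{retract}
If $[\eta]\in\RR(X)$ is constant, then the identity of $X$ extends to a rational map $\P^5\dashrightarrow X$ defined at $\eta$.
\end{prop}

\begin{proof}
Let $\OO$ be the local ring of $\P^5$ at $\eta$; its residue field is $L$. Call a point of $X(L)$ \emph{liftable} if it comes from $X(\OO)$. We must show that $\eta$ is liftable. Constant points are liftable. If $a\ne b$ are liftable and $a\circ b$ is defined, then $a\circ b$ is liftable, because the chord construction can be carried out over $\OO$. It is enough to prove that if $\gamma\colon\P^1_L\to X_L$ is a morphism and $a=\gamma(\infty)$ is liftable, then so is $a'=\gamma(0)$.

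Fix $o\in X(\C)$ and let $\sigma(x)=o\circ x$. Consider the variety of pairs $(y,x)\in\P^5\times(X\smallsetminus o)$ with $y$ on the line $ox$. Near $\eta$ it is an \'etale double cover of $\P^5$, and the points over $\eta$ are $(\eta,\eta)$ and $(\eta,\sigma\eta)$. Let $\OO'$ be its semi-local ring at these two points. Both map to the generic point of $X$ under the second projection. So that projection gives a homomorphism $L\to\OO'$ whose two reductions are $\mathrm{id}$ and $\sigma^*$.

Put $b=\sigma^*a$, and choose $s\in\P^1(\OO')$ with reductions $(0,\infty)$. Then $\gamma(s)$ and $a$ are points of $X(\OO')$, with reductions $(a',b)$ and $(a,b)$.

Since $X(\C)$ is Zariski dense in $X_L$, we can choose $c_1,c_2\in X(\C)$ so that each chord occurring in
\[
u'=(a'\circ c_1)\circ(b\circ c_2),\qquad u=(a\circ c_1)\circ(b\circ c_2)
\]
meets $X$ in three distinct points. Evaluating at $s$ a rational curve from $c_1$ to $c_2$ gives $c\in X(\OO')$ with reductions $(c_1,c_2)$. The point $\gamma(s)\circ c\in X(\OO')$ and its conjugate span a line over $\OO$, whose third point on $X$ reduces to $u'$. Thus $u'$ is liftable. Using $a\circ c$ instead shows that $u$ is liftable.

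Now $a\circ c_1$ is liftable, hence so are
\[
b\circ c_2=u\circ(a\circ c_1),\qquad a'\circ c_1=u'\circ(b\circ c_2),\qquad a'=(a'\circ c_1)\circ c_1.\qedhere
\]
\end{proof}

\subsection{Pairs and triples}
For $x,y,z\in X(L)$, not necessarily distinct, let
\[
\langle x,y\rangle\in\RR(X^{[2]}),\qquad\langle x,y,z\rangle\in\RR(X^{[3]})
\]
be the images of $[(x,y)]$ and $[(x,y,z)]$ under the maps $X^n\dashrightarrow X^{[n]}$. Let $o$ be any point of $X(\C)$.

\begin{lem}\label{pairs}
The class $\langle\eta,\eta\rangle$ is constant. If $\langle\eta,o\rangle$ is constant then so is $[\eta]$.
\end{lem}

\begin{proof}
The chord map $X^{[2]}\dashrightarrow X$ has rational generic fibre, namely the lines through a point; this is the construction of \cite{GS}. So it identifies $\RR(X^{[2]})$ with $\RR(X)$. It sends $\langle\eta,o\rangle$ to $[o\circ\eta]$. Since $x\mapsto o\circ x$ is birational and defined over $\C$, the second claim follows.

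For the first, fix a line $\ell\subset X$ over $\C$, and let $p\in\ell(L)$ lie on the tangent hyperplane at $\eta$. The conic residual to $\ell$ in the plane $\langle\eta,\ell\rangle$ is smooth, by generic smoothness of the projection from $\ell$. So the line $\eta p$ does not lie in $X$. By (R3), the length-2 subscheme of this line supported at $\eta$ represents $\langle\eta,\eta\rangle$. Its image under the chord map is $p$, whose class is constant.
\end{proof}

\begin{lem}\label{triples}
Let $\xi\in X^{[3]}(L)$. Suppose that each point of the support of $\xi$ is R-equivalent to $\eta$ over its residue field. Then $[\xi]=\langle\eta,o,o\rangle$.
\end{lem}

\begin{proof}
The map $X^3\dashrightarrow X^{[3]}$ factors through $X\times X^{[2]}$, so Lemma \ref{pairs} gives $\langle\eta,o,o\rangle=\langle\eta,\eta,\eta\rangle$. We show that this equals $[\xi]$.

Suppose that $\xi$ is not reduced. Then its support consists of $L$-points. Its non-reduced component is either curvilinear or the first-order neighbourhood of a point in a smooth surface. In either case $\xi$ is the limit of a triple of generically distinct points of $X(L[\![s]\!])$. By (R3), $[\xi]=\langle z_1,z_2,z_3\rangle$ with the $z_i$ in the support, and we are done.

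Now suppose that $\xi=\Spec E$ with $E$ an \'etale $L$-algebra. Let $Y$ be the Weil restriction of $X_E$ to $L$, and $g\colon Y\dashrightarrow X^{[3]}_L$ the natural map. The inclusion of $\xi$ is a point of $Y(L)=X(E)$ which $g$ sends to $\xi$. By hypothesis this point is R-equivalent to $\eta_E$. Hence $[\xi]=g_*[\eta_E]$.

Choose a generator $\theta$ of $E$, and an arc $\alpha\in X(L[\![s]\!])$ with $\alpha(0)=\eta$ and $\alpha'(0)\ne0$. The arc $\alpha(\theta s)\in Y(L[\![s]\!])$ tends to $\eta_E$. Its image under $g$ tends to the subscheme $\alpha(\Spec L[s]/s^3)$. By (R3) this subscheme represents $g_*[\eta_E]$. It does not depend on $E$, and taking $E=L^3$ shows that it also represents $\langle\eta,\eta,\eta\rangle$.
\end{proof}

\section{Symmetric powers of a conic bundle}\label{conic}

Let $F$ be a field, and let $S\subset\P^1\times\P^2$ be defined over $F$ by a form $q(t;u)$ of bidegree $(2,2)$. We assume that
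\begin{equation}\label{hyp}
\text{every fibre of $S\to\P^1$ is a conic, and the general one is smooth.}
\end{equation}
Let $S^\circ$ be the union of the smooth fibres. Call an effective zero-cycle on $S^\circ$ \emph{good} if it is reduced and its geometric points lie in distinct fibres. The good cycles of degree $a$ form a smooth dense open subset $S^{(a)}\subset\Sym^aS^\circ$.

\subsection{Residual cycles}
Let $V_m=H^0(\P^1,\OO(m))^{\oplus3}$. Call $v\in V_m$ \emph{regular} if the binary form $q(t;v(t))$ has $2m+2$ distinct zeros and the fibres over them are smooth. Then $v$ is non-zero at each of these zeros, so its graph cuts out a good cycle $Z(v)$ of degree $2m+2$.

For a good cycle $D$, put
\[
V_m(D)=\{v\in V_m: v(t)\text{ is a multiple of }u\text{ for all }(t,u)\in D\}.
\]
Each point of $D$ imposes two linear conditions. A \emph{syzygy of degree $k$} of $v$ is a non-zero $\phi\in V_k$ with $\phi\cdot v=0$. Having no syzygy of degree $k$ is an open condition on $v$, and it excludes syzygies of lower degree.

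\begin{lem}\label{indep}
Suppose that $v\in V_m$ is regular and has no syzygy of degree $n-m-2$. Then every subcycle of $Z(v)$ of degree $n$ imposes $2n$ independent conditions on $V_m$.
\end{lem}

\begin{proof}
We may assume that $F$ is algebraically closed and that the subcycle lies over $t_1,\dots,t_n\in\mathbb A^1$. A dependence among the conditions is a collection of covectors $\phi_i$, not all zero, with $\phi_i\cdot v(t_i)=0$ and $\sum_i\phi_it_i^r=0$ for $0\le r\le m$. Expanding at infinity, the last equations give
\[
\sum_i\frac{\phi_i}{t-t_i}=\frac{\phi(t)}{\prod_i(t-t_i)},\qquad\phi\ne0,\quad\deg\phi\le n-m-2.
\]
The polynomial $\phi\cdot v$ has degree at most $n-2$ and vanishes at every $t_i$. So $\phi$ is a syzygy, a contradiction.
\end{proof}

Fix a good cycle $E$ of degree $j\ge0$ defined over $F$, and positive integers $m,a,b$ with
\[
m\ge j+1,\qquad a+b+j=2m+2.
\]
Put $k=\max(a,b)+j-m-2$. Let $U(E;a,b)$ be the space of triples $([v],D,D')$ in which $v\in V_m$ is regular with no syzygy of degree $k$, and
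\[
Z(v)=E+D+D',\qquad\deg D=a,\quad\deg D'=b.
\]

\begin{prop}\label{residual}
Suppose that some $v\in V_m(E)$ has no syzygy of degree $k$. Then $U(E;a,b)$ is a smooth variety, and its projections to $S^{(a)}$ and $S^{(b)}$ are dominant with rational generic fibres.
\end{prop}

\begin{proof}
We first check, over $\overline F$, that a general $v\in V_m(E)$ is regular. Since $m\ge j+1$, the 1-jet of $v$ at a point $c\in\P^1$ can be prescribed freely, except that $v(c)$ must be a multiple of $u$ if $(c,u)\in E$. There are three cases.

If the fibre over $c$ is singular, then $q(c;v(c))\ne0$ for general $v$ by \eqref{hyp}. If $(c,u)\in E$, then the zero at $c$ is simple for general $v$, because $q(c;\cdot)$ is non-degenerate. For any other $c$, non-degeneracy shows that a multiple zero at $c$ is a condition of codimension 2 on $v$; letting $c$ vary leaves codimension at least 1. Thus $U(E;a,b)$ is non-empty.

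Let $\Omega\subset S^{(a)}$ be the open set where $E+D$ is good and imposes independent conditions on $V_m$. The spaces $V_m(E+D)$ form a vector bundle on $\Omega$. By Lemma \ref{indep}, $U(E;a,b)$ maps into $\Omega$. Since $D'$ is determined by $v$ and $D$, we can identify $U(E;a,b)$ with the open subset of the projectivised bundle where $v$ is regular and has no syzygy of degree $k$. The same argument applies to the other projection.
\end{proof}

\subsection{Changing the parity}

\begin{cor}\label{parity}
If $S$ has a good cycle of odd degree over $F$, then $S^{(3)}$ and $S^{(2)}$ are stably birational over $F$.
\end{cor}

\begin{proof}
First take $E=0$, $m=a\ge2$ and $b=a+2$. Then $k=0$, and $v=(1,t,t^2)$ has no constant syzygy. So $S^{(a)}$ and $S^{(a+2)}$ are stably birational for all $a\ge2$.

Now let $E$ have odd degree $j$, and take
\[
m=2j+1,\qquad a=\tfrac12(3j+5),\qquad b=a-1\ge3.
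\]
Then $k=n-1$, where $n=\frac12(j+1)$. Let $p$ be the binary form of degree $j$ vanishing on the image of $E$. The vector $v=p\cdot(1,t^n,t^{2n})$ lies in $V_m(E)$ and has no syzygy of degree $n-1$. So $S^{(a)}$ and $S^{(a-1)}$ are stably birational, which connects the two parities.
\end{proof}

Next suppose that we are given a point $o\in S^\circ(F)$. Proposition \ref{residual} applies with $m=2$ to $U(0;3,3)$, where $k<0$. It also applies to $U(o;2,3)$, where $k=0$: take $v\in V_2(o)$ whose values at three points form a basis. Sending $([v],D,D')$ to $([v],D+o,D')$ gives a commutative diagram of rational maps over $F$,
\begin{equation}\label{addo}
\begin{array}{ccccc}
S^{(2)}&\longleftarrow&U(o;2,3)&\longrightarrow&S^{(3)}\\
{\scriptstyle+o}\big\downarrow\phantom{\scriptstyle+o}&&\big\downarrow&&\big\|\\
S^{(3)}&\longleftarrow&U(0;3,3)&\longrightarrow&S^{(3)},
\end{array}
\end{equation}
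whose horizontal arrows are dominant with rational generic fibres.

\section{Surfaces residual to a scroll}\label{scroll}

We now assume the hypotheses of Theorem \ref{MAIN}.

\subsection{Construction of the family}
Choose coordinates $x_0,\dots,x_4,w$ on $\P^5$ in which $\Sigma$ is given by $w=0$ and the $2\times2$ minors of
\[
M=\begin{pmatrix}x_0&x_1&x_3\\x_1&x_2&x_4\end{pmatrix}.
\]
Points with $w\ne0$ will be normalised by $w=1$. Let $B\cong\mathbb A^6$ be the space of $2\times3$ matrices. For $A\in B$ and a line $t\subset\C^2$, put
\[
\Pi_{A,t}=\{x\in\P^5:\text{the image of }(M+wA)(x)\text{ lies in }t\}.
\]
This is a plane which meets $\{w=0\}$ in a ruling of $\Sigma$. The planes form a $\P^2$-bundle over $B\times\P^1$, on which $f$ factors as $w\cdot q$. Let $S_A\subset X$ be the union over $t$ of the loci $\{q=0\}\subset\Pi_{A,t}$. The sets $S_A$ are the fibres of a closed subset of $B\times X$.

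For general $A$ the six entries of $M+wA$ are independent. The planes then sweep out a Segre threefold $\P^1\times\P^2$, on which $M+wA=t\otimes u$. In it, $\Sigma$ is the divisor $w=0$ and $S_A$ is a divisor of bidegree $(2,2)$. Since the Segre threefold has degree 3,
\begin{equation}\label{class}
[S_A]=3h^2-\Sigma.
\end{equation}
Let $K=\C(B)$, and let $S\subset X_K$ be the generic surface of the family.

\begin{lem}\label{odd}
The surface $S$ satisfies \eqref{hyp} and has a good cycle of odd degree over $K$.
\end{lem}

\begin{proof}
For fixed $t$ and general $A$, the plane $\Pi_{A,t}$ is a general plane through a line of $X$, so the residual conic is smooth. A smooth cubic fourfold contains only finitely many planes, since distinct planes have distinct classes of square 3 in the definite lattice $H^{2,2}(X,\Z)$ \cite{Vo86}. So a plane $\Pi_{A,t}$ lying in $X_{\overline K}$ would contain a point $x\in X(\C)$ with $w=1$. Then $M(x)+A$ would have rank at most 1, which is false for generic $A$. This proves \eqref{hyp}.

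The class $T$ is algebraic, by the integral Hodge conjecture for cubic fourfolds \cite[Thm.~18]{Vo07}. By the moving lemma over $K$, we can represent it by a cycle disjoint from the curve $S\smallsetminus S^\circ$. Its intersection with $S$ is a zero-cycle on $S^\circ$, whose degree is odd by \eqref{class}. So $S^\circ$ has a closed point of odd degree. Its image $c\in\P^1_K$ has odd degree, and the conic over $K(c)$ has a point of odd degree. This conic therefore has a $K(c)$-point, which is the required cycle.
\end{proof}

Let $B^\circ\subset B$ be a dense open set over which the threefold is a Segre variety and $S_A$ satisfies \eqref{hyp}. Let $\cS^{(a)}\to B^\circ$ be the smooth family with fibres $S_A^{(a)}$. It comes with a morphism $\cS^{(a)}\to X^{[a]}$.

By Lemma \ref{odd} and Corollary \ref{parity}, there is a birational map
\begin{equation}\label{Phi}
\cS^{(3)}\times\P^r\dashrightarrow\cS^{(2)}\times\P^{r+2}
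\end{equation}
over $B^\circ$, for some $r$. We shrink $B^\circ$ so that \eqref{Phi} is an isomorphism between open sets meeting every fibre.

Now choose a complex point $o$ with $w(o)=1$ lying on $S_A^\circ$ for some $A\in B^\circ$, and put
\[
B_o=\{A\in B^\circ:o\in S_A^\circ\},\qquad\cS_o^{(a)}=\cS^{(a)}\times_{B^\circ}B_o.
\]
The set $B_o$ is a non-empty open subset of $\{A:\operatorname{rank}(M(o)+A)=1\}$. So it is smooth and irreducible of dimension 4.

\subsection{Cancelling a point}

\begin{lem}\label{three}
The morphisms $\cS^{(3)}\to X^{[3]}$ and $\cS_o^{(2)}\to X^{[2]}$ are birational.
\end{lem}

\begin{proof}
Let $z_1,z_2,z_3\in S_A$ be points with $w=1$, and write $M(z_i)+A=t_i\otimes u_i$. Suppose that the $t_i$ are pairwise independent and that the $u_i$ form a basis. Then
\[
M(z_1)-M(z_2)=t_1\otimes u_1-t_2\otimes u_2
\]
has kernel the line $\ker u_1\cap\ker u_2$, and on this line $A=-M(z_1)$. The three lines obtained by permuting the indices span $\C^3$. So the points $z_i$ determine $A$.

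The general fibre of $S_A\to\P^1$ is a smooth conic. Hence our assumptions hold whenever $z_1,z_2$ are general points of $S_A$, both for general $z_3$ and for $z_3=o$. The two morphisms are thus injective on dense open sets. Their sources have the same dimensions as their targets, namely 12 and 8.
\end{proof}

\begin{prop}\label{cancel}
The map $\RR(X^{[2]})\to\RR(X^{[3]})$ induced by $D\mapsto D+o$ is injective.
\end{prop}

\begin{proof}
By Lemma \ref{three}, this map is the composition
\[
\RR(\cS^{(2)}_o)\xrightarrow{\ +o\ }\RR(\cS^{(3)}_o)\xrightarrow{\ i_3\ }\RR(\cS^{(3)}),
\]
where $i_a$ is induced by the inclusion $\cS_o^{(a)}\subset\cS^{(a)}$. The first arrow is bijective: apply \eqref{addo} with $F=\C(B_o)$, spread it out to a diagram of complex varieties, and use (R2).

For the second arrow, \eqref{Phi} and its restriction over $B_o$ give a commutative square
\[
\begin{array}{ccc}
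\RR(\cS_o^{(3)})&\xrightarrow{\ \sim\ }&\RR(\cS_o^{(2)})\\
{\scriptstyle i_3}\big\downarrow\phantom{\scriptstyle i_3}&&\phantom{\scriptstyle i_2}\big\downarrow{\scriptstyle i_2}\\
\RR(\cS^{(3)})&\xrightarrow{\ \sim\ }&\RR(\cS^{(2)}).
\end{array}
\]
The composition of $i_2$ with $\RR(\cS^{(2)})\to\RR(X^{[2]})$ is bijective by Lemma \ref{three}. So $i_2$ is injective, and therefore so is $i_3$.
\end{proof}

\subsection{Degenerating to a cone}

\begin{prop}\label{null}
The class $\langle\eta,o,o\rangle\in\RR(X^{[3]})$ is constant.
\end{prop}

\begin{proof}
Take a smooth fibre of $S$ over a $K$-point of $\P^1$, and cut it with a general line. This gives a smooth $K$-point of $\Sym^2S^\circ$. By \eqref{Phi} there is a rational map from $\Sym^2S^\circ\times\P^{r+2}$ to the projective $K$-scheme $\operatorname{Hilb}^3(S)$. The Lang--Nishimura lemma now gives a $K$-point of $\operatorname{Hilb}^3(S)$. That is, there is a morphism
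\[
\rho\colon B'\longrightarrow X^{[3]}
\]
on a dense open set $B'\subset B$, with $\rho(A)\subset S_A$. Since $B$ is rational, the image of $\rho_*$ is the constant class.

Put $A_0=-M(\eta)\in B(L)$. Choose an arc $A(s)\in B(L[\![s]\!])$ with $A(0)=A_0$ and generic point in $B'$. Let $\xi\in X^{[3]}(L)$ be the limit of $\rho(A(s))$. Then $[\xi]$ is constant by (R3), and $\xi$ is supported on $S_{A_0}$. By Lemma \ref{triples}, it remains to show that each closed point $z\in S_{A_0}$ is R-equivalent to $\eta$ over $L(z)$.

We may assume that $z\ne\eta$. The matrix $M+wA_0$ vanishes only at $\eta$, so it has rank 1 at $z$. Its image $t$ there is defined over $L(z)$, and $z$ lies on the locus $\{q=0\}\subset\Pi_{A_0,t}$. The point $\eta$ lies on this locus too, since $f(\eta)=0$ and $w(\eta)\ne0$. Finally, any two rational zeros of a ternary quadratic form are R-equivalent within its zero locus. For a smooth conic this is clear, and otherwise both can be joined by lines to a rational point of the vertex.
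\end{proof}

\subsection{Proof of Theorem \ref{MAIN}}
By Proposition \ref{null} we have $\langle\eta,o,o\rangle=\langle o,o,o\rangle$. Proposition \ref{cancel} then gives $\langle\eta,o\rangle=\langle o,o\rangle$. So $[\eta]$ is constant by Lemma \ref{pairs}, and Proposition \ref{retract} supplies the retraction.\qed

\section{Cubics with no associated K3 surface}\label{lattice}

\subsection{Proof of Theorem \ref{DENSE}}
Cubics containing a smooth cubic scroll are dense in $\cC_{12}$ \cite[\S4.1]{Ha00}. Let $X_0\supset\Sigma$ be a general one. Near $X_0$, the divisor $\cC_{12}$ is the Hodge locus of $\kappa=\Sigma-h^2$, and each of its members contains a deformation of $\Sigma$. It suffices to find divisors of the required kind meeting every neighbourhood of $X_0$.

The class $\kappa$ has square 4 and lies in
\[
\Lambda=H^4_{\rm prim}(X_0,\Z)\cong A_2\oplus U^{\oplus2}\oplus E_8^{\oplus2}.
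\]
The sublattice $\langle h^2,\kappa\rangle$ is unique up to isometries fixing $h^2$ \cite[\S3.2]{Ha00}. So we may choose standard bases $e_i,f_i$ of the two hyperbolic planes with $\kappa=e_1+2f_1$. Put $T_0=3f_1+e_2$, and let $T\in T_0+6\Lambda$. Then
\[
T\cdot\kappa\equiv3\pmod6,\qquad T^2\equiv0\pmod3.
\]

Let $N_T$ be the saturation of $\langle h^2,\kappa,T\rangle$ in $H^4(X_0,\Z)$. The classes $h^2,\kappa,T_0$ span a primitive sublattice of rank 3, so $\langle h^2,\kappa,T\rangle$ has index prime to 3 in $N_T$. Given $z\in N_T$, write $nz=\alpha h^2+\beta\kappa+\gamma T$ with $3\nmid n$. Then
\[
n^2\disc\langle h^2,z\rangle=3(\beta\kappa+\gamma T)^2,\qquad(\beta\kappa+\gamma T)^2\equiv\beta^2\pmod3.
\]
So every such discriminant $d$ is divisible by 3, with $d/3\equiv0$ or $1\pmod3$. But a multiple of 3 satisfying \eqref{adm} has $d/3\equiv2\pmod3$. Hence a cubic with $H^{2,2}(X,\Z)=N_T$ has no associated K3 surface.

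The period map identifies the local deformations of $X_0$ preserving $\kappa$ with a neighbourhood of a point $\omega$ in the period quadric of $\langle h^2,\kappa\rangle^\perp$. Choose a non-zero real class $u$ orthogonal to $h^2$, $\kappa$ and $\omega$. The hyperplane $u^\perp$ meets the quadric transversally at $\omega$. The lines spanned by elements of $T_0+6\Lambda$ are dense in $\P(\Lambda\otimes\mathbb R)$. Taking the direction of $T$ close to that of $u$, we can make the Hodge locus of $T$ pass arbitrarily close to $X_0$.

A very general cubic $X$ on this Hodge locus has $H^{2,2}(X,\Z)=N_T$. It contains a deformation of $\Sigma$ and $T\cdot\kappa$ is odd, so it is retract rational by Theorem \ref{MAIN}. The union of these divisors is dense in $\cC_{12}$, so there are infinitely many of them.

Finally, we use Gu\'er\'e's theorem \cite{Gu} in the following form: if a smooth cubic fourfold is rational, its integral transcendental lattice is Hodge isometric, up to Tate twist and sign, to that of a projective K3 surface. Such a cubic lies in some $\cC_d$ satisfying \eqref{adm}, by \cite[Thm.~3.1 and proof of Thm.~1.3]{AT}. So our cubics are not rational.\qed

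\subsection{Outlook}
We do not know whether all of Voisin's cubics, those in $\cC_d$ with $4\nmid d$, are retract rational. The surfaces of Section \ref{scroll} have analogues for rational scrolls of any degree. However, those conic bundles have more singular fibres, and their odd cycles need not reduce to degree 3. To use them one would need Proposition \ref{cancel} for cycles of higher degree, which we have not been able to prove.

\end{document}
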